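\documentclass[a4paper,UKenglish,cleveref]{lipics-v2021}
\hideLIPIcs
\nolinenumbers

\title{Degrees of boundary cycles and Azumaya orders in dimension three}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}
\Copyright{Claude}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\divi}{\operatorname{div}}
\newcommand{\sExt}{\mathcal{E}\mathit{xt}}

\begin{document}
\maketitle

\begin{abstract}
Auslander and Goldman proved in 1960 that an unramified division algebra over a regular domain of dimension at most two contains an Azumaya order. Antieau and Williams (2014) showed that this fails in dimension six. We show that it already fails in dimension three, which is optimal.

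The example is explicit: it is a quaternion algebra on the norm one torus of a quartic field extension with Galois group $A_4$, for instance over $\bbQ$. The obstruction is the parity of the degree of a zero-cycle, and we compute it by intersection theory on a toric threefold.

As a consequence, purity for $\PGL_2$-torsors fails in dimension three. Over the complex numbers we obtain affine and projective counterexamples of dimension four.
\end{abstract}

\section{Introduction}

Azumaya algebras are the analogue of central simple algebras over a ring, and their classes form its Brauer group. Let $A$ be a regular domain with fraction field $K$. A central division algebra $D$ over $K$ is \emph{unramified} if its class comes from $\Br(A)$. In this case some matrix algebra over $D$ contains an order which is Azumaya over $A$, and a question going back to Auslander and Goldman~\cite{AG} asks: does $D$ itself contain one? This is also the case of $\PGL_n$ in the purity problem for torsors of Colliot-Th\'el\`ene and Sansuc~\cite{CTS}.

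The answer is positive if $\dim A \leq 2$~\cite{AG}. The first negative answer is due to Antieau and Williams~\cite{AW14}, who found a counterexample on a smooth complex affine variety of dimension six; see~\cite{AW15} for further groups. Antieau and Chan~\cite{AC} constructed non-Azumaya maximal orders from dimension three on, but this does not prevent another maximal order of the same algebra from being Azumaya. To our knowledge, the question has remained open in dimensions three, four and five. The gap has a simple origin. A maximal order can fail to be Azumaya only in codimension at least three, and the obstruction of~\cite{AW14} lies in sixth singular cohomology, which vanishes for complex affine varieties of dimension less than six.

In this paper we close the gap. We take our strategy from the work of Gesmundo, Ghosal, Ikenmeyer and Lysikov~\cite{GGIL} on strength decompositions of polynomials. They go beyond a dimension count by stratifying a hypersurface and showing that the degrees of its subvarieties of a given dimension share a common factor. A short decomposition would cut out a cycle whose degree is incompatible with this. In our setting the hypersurface is the boundary of a torus, and the cycle is the singular locus of an order.

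Let $L/k$ be a separable field extension of degree four whose Galois closure has group $A_4$. One may take $k = \bbQ$ and $L = \bbQ[x]/(x^4+8x+12)$, or a suitable extension of $k = \bbC(t)$. Fix a basis $b_1, \dots, b_4$ of $L$ and let
\begin{equation}\label{eq:ring}
A = k[y_1,y_2,y_3,y_4] \big/ \big\langle N_{L/k}(y_1b_1 + \dots + y_4b_4) - 1 \big\rangle .
\end{equation}
This is a regular domain of dimension three. In \Cref{thm:main} we show that a certain Brauer class of $A$, of index two, is represented by an Azumaya algebra of degree $n$ if and only if $n$ is even and $n \geq 4$. Hence the corresponding quaternion division algebra contains no Azumaya order, see \Cref{cor:orders}.

The proof compares two congruences. A representative of degree two would give a reflexive sheaf on a compactification of the torus whose singular points all lie on the boundary. Every Galois invariant zero-cycle on the boundary has even degree (\Cref{lem:even}). On the other hand, Galois invariance restricts the first two Chern classes of the sheaf so much that the number of singular points has to be odd (\Cref{prop:odd}).

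Several ingredients have a history of their own. Forcing the index to be two by means of an algebra of degree six is an idea from~\cite{AW14}. Mohan Kumar~\cite{MK} built stably free modules by removing a hypersurface whose closed points have degree divisible by a prime. Chern classes on a hypersurface complement were recently used by Chen and Zhao~\cite{CZ} to bound the strength of the determinant. The torus~\eqref{eq:ring} and its unramified Brauer class are known from the work of Kunyavski\u{\i}~\cite{Kun}.

In \Cref{sec:complex} we deduce counterexamples on smooth complex fourfolds. Our method does not decide the case of threefolds over an algebraically closed field, see \Cref{conj:complex}.

\section{Preliminaries}

We refer to~\cite{CTSk} for Brauer groups, to~\cite{Ful} for intersection theory and to~\cite{FulT} for toric varieties.

\subsection{Azumaya algebras and twisted modules}\label{sec:twisted}

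An Azumaya algebra has \emph{degree} $n$ if it has rank $n^2$. The \emph{index} of a Brauer class over a field is the degree of the division algebra in this class. It divides the degree of every other representative.

\begin{theorem}[Auslander and Goldman~\cite{AG}]\label{thm:AG}
Let $A$ be a regular domain with fraction field $K$. The map $\Br(A) \to \Br(K)$ is injective. If $\dim A \leq 2$, then every central simple $K$-algebra whose class lies in the image contains an Azumaya order.
\end{theorem}

Let $A \subset R$ be a Galois extension of regular domains with finite group $G$, and let $K \subset F$ be the fraction fields. A $2$-cocycle $c$ of $G$ with values in $R^\times$ defines the crossed product $R *_c G$. This is an Azumaya $A$-algebra, and its class over $K$ is the image of $c$ in $H^2(G, F^\times) \subset \Br(K)$.

\begin{definition}
A \emph{$c$-twisted module} is a finitely generated projective $R$-module $V$ together with $g$-semilinear bijections $\varphi_g \colon V \to V$, for $g \in G$, such that $\varphi_g \varphi_h = c(g,h) \varphi_{gh}$.
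\end{definition}

In other words, $V$ is a module over $R *_c G$ which is finitely generated and projective over $R$. The group $G$ acts on $\End_R(V)$ by conjugation. If $V$ has rank $n > 0$, then $\End_R(V)^G$ is an Azumaya $A$-algebra of degree $n$. It is the endomorphism algebra of $V$ over $R *_c G$, so its class is opposite to that of the crossed product. The following converse is standard.

\begin{proposition}\label{prop:twisted}
Suppose that $R$ is factorial.
\begin{alphaenumerate}
\item The map $H^2(G, R^\times) \to H^2(G, F^\times)$ is injective.
\item Every Azumaya $A$-algebra $\calA$ which is split by $F$ has the form $\End_R(V)^G$ for some cocycle $c$ and some $c$-twisted module $V$.
\end{alphaenumerate}
\end{proposition}
\begin{proof}
The quotient $F^\times / R^\times$ is the group of divisors of $R$. It is a permutation module, so its first cohomology vanishes. This proves (a).

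By \Cref{thm:AG} applied to $R$, we have $\calA \otimes_A R = \End_R(V)$ for a projective module $V$. Since $\Pic(R) = 0$, Morita theory shows that each $g \in G$ acts on this algebra as conjugation by a $g$-semilinear bijection $\varphi_g$ of $V$. The map $\varphi_g\varphi_h\varphi_{gh}^{-1}$ is $R$-linear and central, so it is a unit $c(g,h)$. Taking invariants gives (b).
\end{proof}

\subsection{Reflexive sheaves on threefolds}

Let $X$ be a smooth complete threefold over a field $E$, with canonical class $K_X$. Degrees of zero-cycles are taken over $E$, and we identify $c_3$ and other classes of dimension zero with their degrees. For a coherent sheaf $\calV$ of rank two, put
\[
\Delta(\calV) = 4c_2(\calV) - c_1(\calV)^2 .
\]
In rank two, neither $\Delta$ nor $c_3$ changes when $\calV$ is tensored with a line bundle.

If $\calV$ is reflexive, then it has homological dimension at most one and is locally free outside finitely many points. We write $Z(\calV)$ for the zero-cycle of the finite length sheaf $\sExt^1(\calV, \calO_X)$. It is supported at the points where $\calV$ is not locally free. The next two facts appear in~\cite{Har} for projective space, and we repeat the short proofs.

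\begin{proposition}\label{prop:c3}
Let $\calV$ be a reflexive sheaf of rank two on $X$. Then
\begin{alphaenumerate}
\item $c_3(\calV) = \deg Z(\calV)$;
\item $c_3(\calV) \equiv (c_1(\calV) + K_X) \cdot c_2(\calV) \pmod 2$.
\end{alphaenumerate}
\end{proposition}
\begin{proof}
The dual of the class $[\calV] \in K_0(X)$ is $[\calV^\vee] - [\sExt^1(\calV,\calO_X)]$, and $\calV^\vee \cong \calV \otimes (\det \calV)^{-1}$. A sheaf of finite length with cycle $Z$ has $c_1 = c_2 = 0$ and $c_3 = 2 \deg Z$. Taking third Chern classes gives $-c_3(\calV) = c_3(\calV) - 2 \deg Z(\calV)$, which is (a).

The class $[\calV] - [\calO_X] - [\det \calV]$ has Chern character $-c_2 + \frac12(c_3 - c_1c_2)$. By the Hirzebruch--Riemann--Roch theorem, its Euler characteristic is $\frac12(c_3 - c_1c_2 + K_Xc_2)$. This is an integer, which gives (b).
\end{proof}

\section{Boundary cycles and the degree of Azumaya algebras}

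\subsection{The Brauer class and its representatives}

Let $E/k$ be a Galois extension with group $G = A_4$. The characteristic of $k$ is arbitrary. The group $G$ permutes the basis $e_1, \dots, e_4$ of $\bbZ^4$, and therefore acts on the dual lattices
\[
M = \bbZ^4 / \bbZ(1,1,1,1), \qquad N = \{ a \in \bbZ^4 : a_1 + \dots + a_4 = 0 \}.
\]
Let $R = E[M] = E[x_1, \dots, x_4]/\langle x_1x_2x_3x_4 - 1 \rangle$, where $G$ acts on both $E$ and $M$. We write $\chi^m$ for the monomial with exponent $m \in M$. The ring $R$ is factorial, and $R^\times = E^\times \times M$ as a $G$-module.

Put $A = R^G$. Then $R = A \otimes_k E$, and $A$ is the ring~\eqref{eq:ring} for the fixed field $L$ of a subgroup $C_3 \subset G$ of order three. As before, $K \subset F$ are the fraction fields.

\begin{lemma}\label{lem:cohomology}
We have $H^1(G, M) = 0$ and $H^2(G, M) = \bbZ/2$. The nonzero class $\mu \in H^2(G,M)$ restricts to zero on every cyclic subgroup.
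\end{lemma}
\begin{proof}
We have $\bbZ^4 = \bbZ[G/C_3]$. By Shapiro's lemma, the sequence $0 \to \bbZ \to \bbZ^4 \to M \to 0$ gives
\[
0 \to H^1(G,M) \to H^2(G,\bbZ) \to H^2(C_3,\bbZ) \to H^2(G,M) \to H^3(G,\bbZ) \to 0 .
\]
The map $H^2(G,\bbZ) \to H^2(C_3,\bbZ)$ is the restriction of characters, which is bijective. The group $H^3(G,\bbZ)$ is the Schur multiplier of $A_4$, which has order two. This proves the first statement.

A class of order two restricts to zero on a group of order three. If $H \subset G$ has order two, then $\bbZ^4$ is a free $\bbZ[H]$-module, so $H^2(H,M) = H^3(H,\bbZ) = 0$.
\end{proof}

Fix a cocycle with values in $M$ representing $\mu$, and regard it as a cocycle $c_0$ with values in $R^\times$. Let $\alpha \in \Br(A) \subset \Br(K)$ be the class of $R *_{c_0} G$. It satisfies $2\alpha = 0$.

\begin{proposition}\label{prop:upper}
For every even $n \geq 4$, the class $\alpha$ is represented by an Azumaya $A$-algebra of degree $n$. In particular, the index of $\alpha$ over $K$ divides two.
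\end{proposition}
\begin{proof}
Let $H \subset G$ be cyclic. By \Cref{lem:cohomology}, the cocycle $c_0$ is a coboundary on $H$, so $R$ is a module over $R *_{c_0} H$. The induced module over $R *_{c_0} G$ is a $c_0$-twisted module of rank $[G:H]$. Subgroups of order three and two give the ranks four and six. Direct sums give every even rank $n \geq 4$, and we apply \Cref{sec:twisted}.
\end{proof}

\subsection{An obstruction on the boundary}

We compactify the split torus $T = \Spec R$. Denote the vector $e_i - e_j \in N$ by $ij$. The group $G$ acts simply transitively on these twelve vectors. Their convex hull is a cuboctahedron. It has eight triangular facets, $\{ij, ik, il\}$ and $\{ji, ki, li\}$, and six square facets, $\{ik, il, jl, jk\}$. Here $\{i,j,k,l\} = \{1,2,3,4\}$.

We divide each square into two triangles by the following rule:
\begin{equation}\label{eq:rule}
\text{if $(i,j,k,l)$ is an even permutation, join $ik$ to $jl$.}
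\end{equation}
The two even orderings which describe a given square are $(i,j,k,l)$ and $(j,i,l,k)$, and they give the same diagonal. Let $\Sigma$ be the fan of cones over the resulting twenty triangles. The three vertices of each triangle are the edges of a spanning tree on $\{1,2,3,4\}$, so they form a basis of $N$. Thus $\Sigma$ defines a smooth complete toric threefold $X \supset T$ over $E$.

The rule~\eqref{eq:rule} is invariant under $G$, so the semilinear action of $G$ on $T$ extends to $X$. It preserves degrees over $E$. We do not need $X$ to be projective, and we do not descend it to $k$. The boundary $X \setminus T$ is the union of twelve divisors $D_{ij}$, and $K_X = -\sum D_{ij}$. The group of divisors supported on the boundary is a free $\bbZ[G]$-module of rank one. Hence there is an exact sequence of $G$-modules
\begin{equation}\label{eq:pic}
0 \to M \xrightarrow{\ \divi\ } \bbZ[G] \to \Pic(X) \to 0 ,
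\end{equation}
and $\Pic(X)$ is torsion-free.

\begin{lemma}\label{lem:even}
Every $G$-invariant zero-cycle supported on $X \setminus T$ has even degree.
\end{lemma}
\begin{proof}
The boundary is the disjoint union of the torus orbits $O_\sigma$ for the nonzero cones $\sigma \in \Sigma$. The degree of the part of the cycle lying in $O_\sigma$ depends only on the $G$-orbit of $\sigma$. It is therefore enough to show that these $G$-orbits have even size.

The stabilizer of $\sigma$ fixes the sum of the primitive generators of $\sigma$, which is a nonzero vector of $N$. The Klein four-group fixes no such vector. So the stabilizer has order $1$, $2$ or $3$, and its index is $12$, $6$ or $4$.
\end{proof}

\begin{theorem}\label{thm:obstruction}
Suppose that $\alpha$ is represented by an Azumaya $A$-algebra of degree two. Then there is a reflexive sheaf $\calV$ of rank two on $X$ with the following properties.
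\begin{alphaenumerate}
\item The class of $c_1(\calV)$ in $\Pic(X)/2$ is $G$-invariant, and it is not in the image of $\Pic(X)^G$.
\item The number $\Delta(\calV) \cdot D_{ij}$ does not depend on $ij$.
\item The number $c_3(\calV)$ is even.
\end{alphaenumerate}
\end{theorem}
\begin{proof}
By \Cref{prop:twisted} and since $2\mu = 0$, there is a $c$-twisted module $V$ of rank two, where $c$ is cohomologous to $c_0$ in $H^2(G,R^\times)$. In particular, the component of $c$ in $M$ represents $\mu \neq 0$.

We extend $V$ to $X$. Let $W = V \otimes_R F$. A reflexive extension of $V$ inside $W$ is given by the choice of a lattice in $W$ over the local ring of each boundary divisor. Choose any lattice $\Lambda$ at $D_{12}$. Every boundary divisor is $hD_{12}$ for a unique $h \in G$, and there we choose the lattice $\varphi_h(\Lambda)$. Let $\calV$ be the resulting sheaf.

For $g \in G$, the subsheaf $\varphi_g(\calV)$ of $W$ is isomorphic to $g_*\calV$, and it agrees with $\calV$ on $T$. At $ghD_{12}$ its lattice is $\varphi_g\varphi_h(\Lambda) = c(g,h)\varphi_{gh}(\Lambda)$, which is a scalar multiple of the lattice of $\calV$. Hence there are divisors $B_g$ supported on the boundary such that
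\begin{equation}\label{eq:twist}
g_*\calV \cong \varphi_g(\calV) = \calV(-B_g).
\end{equation}
Applying both sides of $\varphi_g\varphi_h = c(g,h)\varphi_{gh}$ to $\calV$, we find
\begin{equation}\label{eq:cocycle}
B_g + gB_h - B_{gh} = \divi c(g,h).
\end{equation}

From~\eqref{eq:twist} we get $g\,c_1(\calV) = c_1(\calV) - 2[B_g]$, so $c_1(\calV)$ is invariant modulo two. Suppose that $c_1(\calV) - 2[B]$ is invariant for some divisor $B$, which we may take to be supported on the boundary. Since $\Pic(X)$ is torsion-free, it follows that $B_g + gB - B = \divi \chi^{m_g}$ for some $m_g \in M$. By~\eqref{eq:cocycle} and the injectivity of $\divi$ on $M$, the component of $c(g,h)$ in $M$ equals $m_g + gm_h - m_{gh}$. This contradicts $\mu \neq 0$ and proves (a).

By~\eqref{eq:twist}, the class $\Delta(\calV)$ and the cycle $Z(\calV)$ are $G$-invariant. The first fact gives (b), because $G$ is transitive on the boundary divisors. Since $\calV$ is locally free on $T$, the cycle $Z(\calV)$ is supported on the boundary. Now (c) follows from \Cref{lem:even} and \Cref{prop:c3}(a).
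\end{proof}

\subsection[Intersection theory of X]{Intersection theory of $X$}

We now show that conditions (a) and (b) of \Cref{thm:obstruction} are incompatible with (c). All computations take place on the boundary surfaces.

\begin{lemma}\label{lem:star}
Let $(a,j,b,l)$ be an even permutation. The other boundary divisors meeting $D_{ab}$ are, in cyclic order,
\[
D_{al},\quad D_{jl},\quad D_{jb},\quad D_{lb},\quad D_{aj}.
\]
They cut out curves $\Gamma_1, \dots, \Gamma_5$ on $D_{ab}$ with self-intersections $-1,-1,-1,0,0$. Cyclically consecutive curves have intersection number one, and the other pairs are disjoint. Moreover, $D_{ab}|_{D_{ab}} = -\Gamma_1 - \Gamma_5$.
\end{lemma}
\begin{proof}
The vertex $ab$ lies on the triangular facets $\{ab, aj, al\}$ and $\{ab, jb, lb\}$, and on two squares. By~\eqref{eq:rule}, the square $\{ab, al, jl, jb\}$ has the diagonal from $ab$ to $jl$. The permutation $(a,l,j,b)$ is even too, so the square $\{aj, ab, lb, lj\}$ has the diagonal from $aj$ to $lb$. This gives the list of neighbours and their cyclic order.

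Let $p$ and $q$ be the images of $e_a - e_l$ and $e_j - e_a$ in $N/\bbZ(e_a - e_b)$. The five neighbours map to $p$, $p+q$, $q$, $-p$, $-q$. So $D_{ab}$ is the blow-up of $\mathbb{P}^1 \times \mathbb{P}^1$ at a torus fixed point, with exceptional curve $\Gamma_2$, and the intersection numbers follow. The last formula is the restriction to $D_{ab}$ of the relation $\divi x_a \sim 0$.
\end{proof}

Define two divisor classes by
\begin{align*}
\omega &= (D_{12} + D_{13} + D_{14}) + (D_{23} + D_{34} + D_{42}), \\
\omega' &= (D_{21} + D_{31} + D_{41}) + (D_{32} + D_{43} + D_{24}).
\end{align*}
Then $\omega + \omega' = -K_X$, and each bracket is an orbit of the cycle $(2\,3\,4)$. \Cref{lem:star} gives the following values.
\begin{equation}\label{eq:table}
\begin{array}{c|c|c|c|c}
ab & (j,l) & \text{neighbours} & \omega|_{D_{ab}} & \omega^2 \cdot D_{ab} \\ \hline
21 & (3,4) & 24,\ 34,\ 31,\ 41,\ 23 & \Gamma_2 + \Gamma_5 & -1 \\
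32 & (1,4) & 34,\ 14,\ 12,\ 42,\ 31 & \Gamma_1 + \Gamma_2 + \Gamma_3 + \Gamma_4 & 3
\end{array}
\end{equation}

\begin{lemma}\label{lem:c1}
The $G$-invariant classes in $\Pic(X)/2$ which are not in the image of $\Pic(X)^G$ are those of $\omega$ and $\omega'$.
\end{lemma}
\begin{proof}
By~\eqref{eq:pic} and \Cref{lem:cohomology}, we have $\Pic(X)^G = \bbZ K_X$ and $H^1(G,\Pic(X)) = \bbZ/2$. Since $\Pic(X)$ is torsion-free, there is an exact sequence
\[
0 \to \Pic(X)^G/2 \to (\Pic(X)/2)^G \to H^1(G,\Pic(X)) \to 0 .
\]
So the middle group has four elements. As $\omega' \equiv \omega + K_X$ modulo two, it remains to check that $\omega$ is invariant modulo two and is congruent to neither $0$ nor $K_X$.

The group $G$ is generated by $(2\,3\,4)$, which fixes $\omega$, and by $g = (1\,2)(3\,4)$. Modulo two we have
\[
g\omega - \omega \equiv D_{12} + D_{21} + D_{13} + D_{31} + D_{24} + D_{42} + D_{34} + D_{43} \equiv \divi(x_2x_3).
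\]
This proves the invariance. Next, consider the curve $\Gamma_2$ on $D_{21}$. By~\eqref{eq:table} we have $\omega \cdot \Gamma_2 = -1$. By \Cref{lem:star}, the class $-K_X$ restricts to $\Gamma_2 + \Gamma_3 + \Gamma_4$, so $K_X \cdot \Gamma_2 = 0$.
\end{proof}

\begin{proposition}\label{prop:odd}
If a reflexive sheaf $\calV$ of rank two on $X$ satisfies conditions (a) and (b) of \Cref{thm:obstruction}, then $c_3(\calV)$ is odd.
\end{proposition}
\begin{proof}
By \Cref{lem:c1}, after tensoring with a line bundle we may assume that $c_1(\calV)$ equals $\omega$ or $\omega'$. This changes neither $\Delta$ nor $c_3$.

The permutations $(i,j,k,l)$ and $(k,l,i,j)$ have the same sign, so the map $-1$ on $N$ preserves~\eqref{eq:rule}. It induces an automorphism of $X$ which sends $D_{ij}$ to $D_{ji}$, and so exchanges $\omega$ and $\omega'$. Thus we may assume that $c_1(\calV) = \omega$.

Let $\delta$ be the common value of the numbers $\Delta(\calV) \cdot D_{ij}$. Then
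\[
c_2(\calV) \cdot D_{ij} = \tfrac14 \big( \delta + \omega^2 \cdot D_{ij} \big).
\]
The right-hand side is constant on the orbits of $(2\,3\,4)$. Let $s$ be the integer $c_2(\calV) \cdot D_{21}$. By~\eqref{eq:table} we have $c_2(\calV) \cdot D_{32} = s + 1$. Since $\omega + K_X = -\omega'$, \Cref{prop:c3}(b) gives
\[
c_3(\calV) \equiv \omega' \cdot c_2(\calV) = 3s + 3(s+1) \equiv 1 \pmod 2 . \qedhere
\]
\end{proof}

\begin{theorem}\label{thm:main}
The class $\alpha \in \Br(A)$ has index two over $K$. It is represented by an Azumaya $A$-algebra of degree $n$ if and only if $n$ is even and $n \geq 4$.
\end{theorem}
\begin{proof}
By \Cref{thm:obstruction} and \Cref{prop:odd}, there is no representative of degree two. In particular $\alpha \neq 0$, since the zero class is represented by the algebra of $2 \times 2$ matrices. By \Cref{thm:AG} and \Cref{prop:upper}, the index is two. This excludes odd degrees, and \Cref{prop:upper} provides the remaining ones.
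\end{proof}

\begin{corollary}\label{cor:orders}
Let $D$ be the quaternion division algebra over $K$ with class $\alpha$.
\begin{alphaenumerate}
\item The algebra $D$ is unramified and contains no Azumaya order over $A$. Hence the bound $\dim A \leq 2$ in \Cref{thm:AG} is optimal.
\item The $\PGL_2$-torsor over $K$ defined by $D$ extends to $A_{\mathfrak p}$ for every prime $\mathfrak p$ of height at most two, but it does not extend to $A$.
\item There is an Azumaya $A$-algebra of degree six which is not a tensor product of Azumaya algebras of degrees two and three.
\end{alphaenumerate}
\end{corollary}
\begin{proof}
An Azumaya order in $D$ would represent $\alpha$ and have degree two, which proves (a). Torsors under $\PGL_2$ correspond to Azumaya algebras of degree two, so (b) follows from (a) and from \Cref{thm:AG} applied to $A_{\mathfrak p}$.

For (c), take a representative of $\alpha$ of degree six. In a factorization, the class of the factor of degree three would be killed by both two and three. The factor of degree two would then represent $\alpha$.
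\end{proof}

\section{Counterexamples over the complex numbers}\label{sec:complex}

Taking for $k$ the function field of a curve turns the threefold into a complex fourfold.

\begin{theorem}
There are a smooth projective complex fourfold $Y$, a dense affine open subset $U \subset Y$ and a class $\alpha \in \Br(Y)$ of index two over $\bbC(Y)$, such that $\alpha$ has no Azumaya representative of degree two on $Y$ or on $U$.
\end{theorem}
\begin{proof}
Let $B$ be a smooth projective complex curve of genus two. Its fundamental group surjects onto a free group of rank two, so there is a connected \'etale Galois cover $C \to B$ with group $G$. Put $k = \bbC(B)$ and $E = \bbC(C)$.

The cones over the faces of the cuboctahedron define a projective toric threefold over $\bbC$ with six ordinary double points. Let $X'$ be its blow-up at these points. It is smooth and projective, it carries an action of $G$, and it contains the torus $T' = \Spec \bbC[M]$. The group $G$ acts freely on $C \times X'$, so $Y = (C \times X')/G$ is a smooth projective fourfold.

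The open subset $Y^\circ = (C \times T')/G$ is affine over $B$, with generic fibre $\Spec A$. Let $U \subset Y^\circ$ be the preimage of the complement of a point of $B$. The cocycle $c_0$ takes values in the units of $C \times T'$, so the crossed product, and hence $\alpha$, is defined on $Y^\circ$.

Let $P$ be a component of $Y \setminus Y^\circ$. It is the image of a divisor $C \times P'$, where $P'$ is a boundary divisor of $X'$. The stabilizer $H$ of $P'$ fixes a nonzero vector of $N$, so it is cyclic, as in \Cref{lem:even}. By \Cref{lem:cohomology}, the field $F^H$ splits $\alpha$. Since $H$ is a decomposition group at $P$, the field $F^H$ embeds in the completion of $K$ at $P$. Thus $\alpha$ has no residue along $P$, and purity for the Brauer group~\cite{CTSk} gives $\alpha \in \Br(Y)$.

A representative of degree two on $Y$ or on $U$ would restrict to one on $\Spec A$, contrary to \Cref{thm:main}.
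\end{proof}

Products with affine or projective spaces give complex counterexamples in every dimension at least four, since a representative of degree two could be restricted to a section.

Dimension three over $\bbC$ is not covered. Our argument needs a boundary whose closed points have even degree, as well as few Galois invariant curve classes, and both come from the ground field. On a projective threefold no boundary is needed, and a Noether--Lefschetz type condition could play the role of Galois invariance. We have not constructed such an example.

\begin{conjecture}\label{conj:complex}
There is a smooth projective complex threefold with a Brauer class of index two which has no Azumaya representative of degree two.
\end{conjecture}

\begin{thebibliography}{99}

\bibitem{AC}
B.~Antieau and K.~Chan.
Maximal orders in unramified central simple algebras.
\emph{J. Algebra}, 2016.

\bibitem{AW14}
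B.~Antieau and B.~Williams.
Unramified division algebras do not always contain Azumaya maximal orders.
\emph{Invent. Math.}, 197:47--56, 2014.

\bibitem{AW15}
B.~Antieau and B.~Williams.
Topology and purity for torsors.
\emph{Doc. Math.}, 20:333--355, 2015.

\bibitem{AG}
M.~Auslander and O.~Goldman.
The Brauer group of a commutative ring.
\emph{Trans. Amer. Math. Soc.}, 97:367--409, 1960.

\bibitem{CZ}
Q.~Chen and Y.~Zhao.
Lower bounds on the strength of the determinant.
arXiv:2607.21015, 2026.

\bibitem{CTS}
J.-L.~Colliot-Th\'el\`ene and J.-J.~Sansuc.
Fibr\'es quadratiques et composantes connexes r\'eelles.
\emph{Math. Ann.}, 244:105--134, 1979.

\bibitem{CTSk}
J.-L.~Colliot-Th\'el\`ene and A.~N.~Skorobogatov.
\emph{The Brauer--Grothendieck Group}.
Springer, 2021.

\bibitem{FulT}
W.~Fulton.
\emph{Introduction to Toric Varieties}.
Princeton University Press, 1993.

\bibitem{Ful}
W.~Fulton.
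\emph{Intersection Theory}.
Springer, second edition, 1998.

\bibitem{GGIL}
F.~Gesmundo, P.~Ghosal, C.~Ikenmeyer and V.~Lysikov.
Degree-restricted strength decompositions and algebraic branching programs.
arXiv preprint, 2022.

\bibitem{Har}
R.~Hartshorne.
Stable reflexive sheaves.
\emph{Math. Ann.}, 254:121--176, 1980.

\bibitem{Kun}
B.~\`E.~Kunyavski\u{\i}.
Arithmetic properties of three-dimensional algebraic tori.
\emph{J. Soviet Math.}, 26, 1984.

\bibitem{MK}
N.~Mohan Kumar.
Stably free modules.
\emph{Amer. J. Math.}, 107:1439--1444, 1985.

\end{thebibliography}

\end{document}
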